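# The weak null condition does not imply global existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the weak null conjecture for semilinear wave systems $\Box u=F(\partial u)$ on $\mathbb R^{1+3}$. In our first example every solution of the asymptotic system is a polynomial in $s=\log r$, yet arbitrarily small $C_0^\infty$ data blow up. Our second example is purely quadratic, and its lifespan satisfies $\log T_\varepsilon\asymp\varepsilon^{-1}\log(1/\varepsilon)$. We prove that every weak null system of this form has a lifespan of at least this order. So the weak null condition improves the almost global lifespan $\exp(c/\varepsilon)$ by exactly one logarithm in the exponent. We also show that boundedness of the asymptotic flow does imply global existence.

## 1. Introduction

Let $\Box=\partial_t^2-\Delta$ on $\mathbb R^{1+3}$, and consider

$$\Box u=F(\partial u),\qquad (u,\partial_tu)|_{t=0}=\varepsilon(u_0,u_1),\qquad u_0,u_1\in C_0^\infty(\mathbb R^3;\mathbb R^m).\tag{1.1}$$

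Here $F$ is a polynomial vanishing to second order at $0$, with quadratic part $Q$. Let $T_\varepsilon$ be the lifespan of the smooth solution. We write $r=|x|$, $\omega=x/r$, $q=r-t$ and $\dot u=\partial_tu$.

### Previous results

John and Klainerman [7] proved the almost global bound $T_\varepsilon\ge e^{c/\varepsilon}$. For $F=Q$, Keel, Smith and Sogge [11] gave a proof that also works outside nontrapping obstacles. Global existence fails in general (John [6]). It holds under the null condition (Christodoulou [2], Klainerman [15]), but that condition is not necessary. The basic question is therefore which nonlinearities have global, and not merely almost global, small solutions.

The expected answer uses Hörmander's asymptotic system [4]. Put $u\approx r^{-1}U(s,q,\omega)$ with $s=\log r$. Then $Y=-\partial_qU\approx r\dot u$ formally solves

$$\partial_sY=Q_\omega(Y):=\tfrac12Q(Y,-\omega_1Y,-\omega_2Y,-\omega_3Y).\tag{1.2}$$

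The *weak null condition* of Lindblad and Rodnianski [18] asks that the solutions of (1.2) be global and grow at most exponentially in $s$, together with their derivatives. We use it in the following uniform form: the flow $\Phi_s^\omega$ of (1.2) exists for all $s\ge0$, and

$$|\partial_{Y,\omega}^k\Phi^\omega_s(Y)|\le C_ke^{C_ks}\qquad(|Y|\le1,\ s\ge0,\ k\ge0).\tag{WN}$$

Since $\Phi_s^\omega(\varepsilon Y)=\varepsilon\Phi^\omega_{\varepsilon s}(Y)$, solutions of initial size $\varepsilon$ are then $O(\varepsilon r^{C\varepsilon})$.

The *weak null conjecture* asserts that this condition implies global existence for small data. The question comes from [18] and [19, p. 1405]. It is stated as a conjecture by Deng and Pusateri [3] and, for differentiated semilinear terms, by Keir [12, Conjecture 5.3.2].

Global existence is known for the Einstein equations in wave coordinates [19], and under additional structural hypotheses by Alinhac [1], Katayama [9], Katayama, Matoba and Sunagawa [10], and Keir [12]. Keir [13] also proved it when the asymptotic system is bounded and is stable under exponentially decaying forcing.

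Kadar [8] disproved the formulation in [3] by using *undifferentiated* nonlinear terms, whose effect at timelike infinity the asymptotic system does not describe. To our knowledge the conjecture for derivative nonlinearities has remained open, even for (1.1).

### New results

Our first system has eleven real unknowns. With $w=(w_0,w_1,w_2,w_3)$, it is

$$\begin{aligned}
&\Box a=\Box b=\Box v=0,\\
&\Box p_1=2\dot a^2,\qquad \Box p_2=2\dot p_1^2,\qquad \Box p_3=2\dot p_2^2,\\
&\Box w_0=2\dot p_3\dot w_3+\dot v^4,\qquad \Box w_1=2\dot a\dot w_0,\qquad \Box w_2=2\dot b\dot w_0,\\
&\Box w_3=2(\dot a\dot w_2-\dot b\dot w_1),\\
&\Box z=\dot z^4+|\dot w|^4 .
\end{aligned}\tag{I}$$

**Theorem 1.** *The asymptotic flow $\Phi_s(Y)$ of (I) is independent of $\omega$ and is a polynomial in $(s,Y)$. In particular (WN) holds. Nevertheless, there are $u_0,u_1\in C_0^\infty$ such that $T_\varepsilon<\infty$ for all $\varepsilon$ in an open dense subset of $(0,\infty)$.*

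Our second system is purely quadratic, so it belongs to the class studied in [11]. Let $Q_0(u)=\dot u^2-|\nabla_xu|^2$. The unknowns $a,v,p,z$ are real and $b,g$ are complex, giving eight real unknowns:

$$\begin{aligned}
&\Box a=\Box v=0,\qquad \Box b=(1+2i)\dot a\dot b,\\
&\Box g=4i\,\dot a\dot g+2(\operatorname{Re}\dot b)^2,\qquad \Box p=2(\operatorname{Re}\dot b)^2,\\
&\Box z=-2(\dot p+3\operatorname{Re}\dot g)\,\dot z+Q_0(z)-Q_0(v).
\end{aligned}\tag{II}$$

**Theorem 2.** *System (II) satisfies (WN). There are radial $u_0,u_1\in C_0^\infty$ such that, for every sufficiently small $\varepsilon>0$,*
$$T_\varepsilon\le\exp\big(4\varepsilon^{-1}\log(1/\varepsilon)\big).$$

This is optimal up to the constant. For any system (1.1), define
$$\mathcal G(s)=\sup\{|\Phi^\omega_\sigma(Y)|:\ 0\le\sigma\le s,\ |Y|\le1,\ \omega\in S^2\},$$
with $\mathcal G(s)=\infty$ if one of these orbits blows up by time $s$.

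**Theorem 3.** *Given $F,u_0,u_1$, there are $c,C,\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$,*
$$\varepsilon\,\mathcal G\big(C\varepsilon\log(2+T)\big)\le c\quad\Longrightarrow\quad T_\varepsilon>T.\tag{1.3}$$
*In particular, for small $\varepsilon$:*

1. *(WN) implies $T_\varepsilon\ge\exp\big(c'\varepsilon^{-1}\log(1/\varepsilon)\big)$ for some $c'>0$.*
2. *If $\mathcal G$ is bounded, then $T_\varepsilon=\infty$.*

Theorems 2 and 3 determine the order of the lifespan that the weak null condition guarantees. Part 2 removes the stability hypothesis of [13] for the problem (1.1). Theorem 1 shows that boundedness there cannot be relaxed to polynomial growth.

### The two mechanisms

The asymptotic system follows only radial light rays, on which $q$ is constant. A ray with impact parameter $\sqrt T$ is still crossing the cones $q=\text{const}$ at time $T$. In (I), a cancellation that is exact on each radial ray fails on these skew rays. The resulting amplification exceeds every power of $T$. We detect it by geometric optics and duality, in the manner of Lax [17] and Hörmander [5]. We excite the skew rays with a product of four spherical waves, an idea borrowed from inverse problems [16].

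In (II), the last unknown is alternately damped and amplified. In the asymptotic system each amplification is offset by the damping that precedes it. A null form, invisible in (1.2), injects a tiny signal after the damping is over. Nirenberg's transformation $z\mapsto e^{-z}$ (see [14]) turns the amplified signal into blow-up.

We use local existence, uniqueness and finite propagation speed without comment. Notation introduced in each section below is local to that section.

## 2. Proof of Theorem 1

### 2.1. The asymptotic system

Denote the components of $Y$ by capital letters. Then $A,B,V,Z$ are constant, and
$$P_1'=A^2,\qquad P_2'=P_1^2,\qquad P_3'=P_2^2,$$
$$W_0'=P_3W_3,\qquad W_1'=AW_0,\qquad W_2'=BW_0,\qquad W_3'=AW_2-BW_1.$$
The quantity $AW_2-BW_1$ is conserved. We can therefore integrate successively for $P_1,P_2,P_3,W_3,W_0,W_1,W_2$. The flow is a polynomial in $(s,Y)$, of degree $10$ in $s$.

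### 2.2. Reduction to a linear problem

The first ten unknowns of (I) are found by solving linear systems in succession. They exist globally and depend continuously on the data, in $C^\infty$ on compact time intervals.

Suppose the data are supported in $|x|\le25$ and $z$ is global. By Hölder's inequality, $I(t)=\int\dot z\,dx$ satisfies
$$I'\ge c(1+t)^{-9}I^4+\int|\dot w|^4dx.$$
If $I(t)>0$, integrating $-(I^{-3})'\ge3c(1+t)^{-9}$ over $[t,\infty)$ gives $I(t)\le C_*(1+t)^{8/3}$, with $C_*$ absolute. Write $\|\cdot\|_{(t)}$ for the norm of $L^4([0,t]\times\mathbb R^3)$. Global existence thus implies

$$\|\dot w\|_{(t)}^4\le C_*(1+t)^{8/3}-I(0)\qquad\text{for all }t\ge0.\tag{2.1}$$

We will find data that violate (2.1). Fix $\varepsilon>0$. Constants in the rest of this section may depend on it.

Choose $h_a,h_b\in C_0^\infty((1,6))$ with $h_a'(q)=-1$ and $h_b'(q)=-q$ on $[2,5]$. For $t\ge0$ take the free waves $a=\varepsilon h_a(q)/r$ and $b=\varepsilon h_b(q)/r$. Then

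$$\dot a=\varepsilon/r,\qquad \dot b=q\,\dot a\qquad(2\le q\le5).\tag{2.2}$$

Give $p_j,w,z$ zero data. The data of $v$ will be chosen at the end.

**Lemma 4.** *For every space-time multi-index $\alpha$,*
$$|\partial^\alpha(\dot a,\dot b,\dot p_3)|\le C_\alpha(1+t)^7.$$
*Moreover, $\dot p_3\asymp t^{-1}(\log t)^7$ for $2\le q\le5$ and $t$ large.*

*Proof.* The norms $\sum_{|\alpha|\le k}\|\partial^\alpha f(t)\|_{L^2}$ are algebra norms for $k\ge2$. By the energy inequality, these norms of $\dot a,\dot b$ are bounded. Those of $\dot p_1,\dot p_2,\dot p_3$ are then $O(1+t)$, $O((1+t)^3)$ and $O((1+t)^7)$. Sobolev embedding gives the first claim.

Say that a radial function $u$ has *type* $k$ if:

- $u=0$ for $q\ge6$;
- $|r\dot u|\le C\log^k(2+t)$ for $q\ge2$;
- $r\dot u\ge c\log^kt$ for $2\le q\le5$ and large $t$.

Suppose $u$ has type $k$ and $\Box p=2\dot u^2$ with zero data. For $q\ge2$, d'Alembert's formula gives
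$$r\dot p(t,r)=\int_0^t(r\dot u^2)(\tau,q+\tau)\,d\tau+\int_0^t(r\dot u^2)(\tau,r+t-\tau)\,d\tau.$$
The second integrand is nonnegative and vanishes unless $t-\tau\le2$. So the second integral is $O(\log^{2k}(2+t))$. The first integral is $O(\log^{2k+1}(2+t))$, and is at least $c\log^{2k+1}t$ for $2\le q\le5$ and large $t$. Hence $p$ has type $2k+1$. Since $a$ has type $0$, $p_3$ has type $7$. ∎

Define
$$\mathcal P=\Box-2\mathcal A\partial_t,\qquad \mathcal Aw=(\dot p_3w_3,\ \dot aw_0,\ \dot bw_0,\ \dot aw_2-\dot bw_1).$$
For a smooth scalar function $f$, let $Ef$ be the solution of $\mathcal Pw=(f,0,0,0)$ with zero data. In (I) we have $w=E(\dot v^4)$.

For large $T$, let $\mathcal B_T\subset\mathbb R^{1+3}$ be the open ball of radius $1/10$ centred at $(T,x_T)$, where
$$x_T=\Big(\sqrt{(T+7/2)^2-T},\ \sqrt T,\ 0\Big).$$
At its centre $q=7/2$. Put $f^\sharp(t,x)=f(t,x)+f(t,-x_1,x_2,x_3)$.

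### 2.3. Amplification along skew rays

**Proposition 5.** *There is no $N$ such that, for all large $T$,*
$$\|\partial_tEf^\sharp\|_{(2T)}\le T^N\|f\|_{C^N}\qquad\text{for all }f\in C_0^\infty(\mathcal B_T;\mathbb C).\tag{2.3}$$

*Proof.* Suppose (2.3) holds. We will fix a large constant $K$, then an integer $J$, and finally let $T\to\infty$. Set
$$\gamma=(\log T)^{7/4},\qquad \ell=KT\gamma^{-1}\log T=o(T),\qquad \varphi=t-x_1,\qquad X=\partial_t+\partial_1 .$$
Let $y=(x_1-t,x_2,x_3)$, so that $Xy=0$. Let $y_T$ be the value of $y$ at $(T,x_T)$. We work in the tube
$$\mathcal T=\{T-1\le t\le T+\ell,\ |y-y_T|\le1/2\}.$$
In $\mathcal T$ we have $r\sim x_1\sim T$ and $x_2^2+x_3^2\sim T$. Hence
$$\kappa:=-Xq=1-x_1/r\sim\frac1{2T}.$$
Since $3\le q\le4$ on the section $t=T$, and $\ell=o(T)$, we have $2\le q\le5$ throughout $\mathcal T$.

*Step 1: the transport equation.* The transpose of $\mathcal P$ is $\mathcal P^{\top}\psi=\Box\psi+2\partial_t(\mathcal A^{\top}\psi)$, and

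$$\mathcal P^{\top}(e^{i\mu\varphi}\psi)=e^{i\mu\varphi}\big[2i\mu(X+\mathcal A^{\top})\psi+\mathcal P^{\top}\psi\big].\tag{2.4}$$

Here
$$\mathcal A^{\top}\psi=(\dot a\psi_1+\dot b\psi_2,\ -\dot b\psi_3,\ \dot a\psi_3,\ \dot p_3\psi_0).$$
Introduce
$$\Psi=S\psi=\big(\psi_0,\ \gamma^{-1}(\psi_1+q\psi_2),\ \gamma^{-2}\psi_2,\ \gamma^{-3}\psi_3\big).$$
By (2.2), the equation $(X+\mathcal A^{\top})\psi=0$ is equivalent to the cyclic system

$$\begin{aligned}-X\Psi_0&=\gamma\dot a\,\Psi_1,& -X\Psi_1&=\gamma\kappa\,\Psi_2,\\ -X\Psi_2&=\gamma\dot a\,\Psi_3,& -X\Psi_3&=\gamma^{-3}\dot p_3\,\Psi_0.\end{aligned}\tag{2.5}$$

On a radial ray $\kappa$ would vanish and the cycle would be broken. In $\mathcal T$, Lemma 4 shows that all four coefficients lie in $[c_0\gamma/T,\ C_0\gamma/T]$. The constants $c_0,C_0>0$ do not depend on $K$.

Fix a nonnegative $\theta\in C_0^\infty(|y|<1/2)$ equal to $1$ on $|y|\le1/4$. Let $\psi^{(0)}$ solve $(X+\mathcal A^{\top})\psi^{(0)}=0$, with
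$$S\psi^{(0)}=\theta(y-y_T)\,(1,1,1,1)\qquad\text{at }t=T+\ell.$$
The coefficients in (2.5) are positive. By comparison, every component of $S\psi^{(0)}$ is at least $\theta(y-y_T)\exp(c_0\gamma(T+\ell-t)/T)$. In particular,

$$\psi^{(0)}_0\ge\tfrac12T^{c_0K}\qquad\text{on }\mathcal B_T.\tag{2.6}$$

*Step 2: higher amplitudes.* For $j\ge1$ solve
$$2i(X+\mathcal A^{\top})\psi^{(j)}=-\mathcal P^{\top}\psi^{(j-1)},\qquad \psi^{(j)}|_{t=T+\ell}=0.$$
All the $\psi^{(j)}$ vanish near the lateral boundary of $\mathcal T$.

Let $M(t)=\exp(C_0\gamma(T+\ell-t)/T)$ and $\|\psi\|_M=\sup_{\mathcal T}|\psi|/M$. By (2.5), the propagator of $X+\mathcal A^{\top}$ from time $t'$ to time $t\le t'$ has norm at most $C\gamma^3M(t)/M(t')$. Duhamel's formula gives

$$\|\psi\|_M\le T^2\Big(\sup_{t=T+\ell}|\psi|+\|(X+\mathcal A^{\top})\psi\|_M\Big).\tag{2.7}$$

We claim that

$$\|\partial^\alpha\psi^{(j)}\|_M\le C_{\alpha,j}\,T^{3+20j+9|\alpha|}.\tag{2.8}$$

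Use the coordinates $(t,y)$ and induct on $j$. For each $j$, first treat the derivatives $\partial_y^\alpha$ by induction on $|\alpha|$. There are three contributions to the right side of (2.7).

- The final values of $\partial_y^\alpha\psi^{(j)}$ are $O(\gamma^3)$.
- The commutator $[\partial_y^\alpha,\mathcal A^{\top}]$ has order at most $|\alpha|-1$, and its coefficients are $O(T^7)$ by Lemma 4.
- For $j\ge1$, the induction hypothesis gives $\|\partial^\alpha\mathcal P^{\top}\psi^{(j-1)}\|_M\le CT^{1+20j+9|\alpha|}$.

Each contribution is $O(T^{1+20j+9|\alpha|})$, so (2.7) gives (2.8) for $\partial_y^\alpha$. Derivatives involving $X$ are then read off from the transport equation. This proves (2.8). It is essential that the large factor $M$ occurs only once, whatever $j$ is.

*Step 3: duality.* Fix $J>C_0K+21$. For $T^{21}\le\mu\le2T^{21}$ put
$$\psi^\mu=e^{i\mu\varphi}\sum_{j=0}^J\mu^{-j}\psi^{(j)}.$$
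By (2.4), (2.8) and $M\le2T^{C_0K}$,
$$|\mathcal P^{\top}\psi^\mu|=\mu^{-J}|\mathcal P^{\top}\psi^{(J)}|\le CT^{21-J+C_0K}\le1.$$
For $t\ge T+\ell-1$ we have $M\le2$. There $|\psi^\mu|\le CT^3$ and $|\partial\psi^\mu|\le CT^{24}$. Take a cutoff $\chi(t)$ with uniformly bounded derivatives, equal to $1$ for $t\le T+\ell-1$ and to $0$ near $T+\ell$. Then
$$|\mathcal P^{\top}(\chi\psi^\mu)|\le CT^{24}\qquad\text{in }\mathcal T.$$

Let $f_0\in C_0^\infty(\mathcal B_T)$ be a translate of a fixed nonnegative function of integral one. Put $f=e^{-i\mu\varphi}f_0$ and $w=Ef^\sharp$. Then $w=0$ for $t\le T-1/2$, and $f^\sharp=f$ on $\mathcal T$. By Hölder's inequality and (2.3),
$$\|w\|_{L^1(\mathcal T)}\le CT^2\|\dot w\|_{(2T)}\le CT^{22N+2}.$$
Integration by parts now gives
$$\Big|\sum_{j=0}^J\mu^{-j}\int f_0\,\psi_0^{(j)}\Big|=\Big|\int_{\mathcal T}w\cdot\mathcal P^{\top}(\chi\psi^\mu)\Big|\le CT^{22N+26}.$$
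The sum is a polynomial of degree at most $J$ in the variable $T^{21}/\mu\in[1/2,1]$. All norms on such polynomials are equivalent, so its constant term is also $O(T^{22N+26})$. By (2.6),
$$T^{c_0K}\le C\,T^{22N+26},$$
with $C$ independent of $T$. This is false for large $T$ if $K>(22N+26)/c_0$. ∎

### 2.4. Four free waves generate every source

Let $\mathcal D$ be the Fréchet space of real smooth Cauchy data supported in $|x|\le25$. Let $v_D$ be the free wave with data $D$. For $n\in\mathbb N$, the set
$$\mathcal F_{\varepsilon,n}=\big\{D\in\mathcal D:\ \|\partial_tE(\dot v_D^4)\|_{(t)}\le n(1+t)\ \text{ for all }t\ge0\big\}$$
is closed.

**Proposition 6.** *$\mathcal F_{\varepsilon,n}$ has empty interior.*

*Proof.* Suppose $D_*$ is an interior point. We will deduce (2.3).

Apply the identity
$$\sum_{\sigma\in\{\pm1\}^4}\sigma_0\sigma_1\sigma_2\sigma_3\Big(\lambda+\sum_j\sigma_j\lambda_j\Big)^4=384\,\lambda_0\lambda_1\lambda_2\lambda_3$$
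with $\lambda=\dot v_{D_*}$ and $\lambda_j=\dot v_{D_j}$, where the $D_j$ are small. By homogeneity, there is $k$ such that

$$\|\partial_tE(\dot v_{D_0}\dot v_{D_1}\dot v_{D_2}\dot v_{D_3})\|_{(t)}\le C(1+t)\prod_{j=0}^3\|D_j\|_{C^k}\tag{2.9}$$

for all $D_j\in\mathcal D$. By multilinearity this extends to complex data.

*Coordinates.* Let $o_0=0$, $o_1=e_2$, $o_2=-e_2$ and $o_3=e_3$. Put $r_j=|x-o_j|$, $q_j=r_j-t$ and $\mathbf q=(q_0,\dots,q_3)$. Then $|q_i-q_j|\le2$ everywhere, and $\mathbf q(\mathcal B_T)\subset(2,5)^4$. Also
$$r_1^2=r_0^2-2x_2+1,\qquad r_2^2=r_0^2+2x_2+1,\qquad r_3^2=r_0^2-2x_3+1.$$
Let $d=q_1+q_2-2q_0=r_1+r_2-2r_0$. This is a second difference of $|x|$ in the $x_2$ direction, so $d\asymp1/T$ on $\mathcal B_T$. Adding the first two identities gives
$$2td+q_1^2+q_2^2-2q_0^2=2.$$
So wherever $d\ne0$, the vector $\mathbf q$ determines $t$, then the $r_j$, and then $x_2$, $x_3$ and $x_1^2$. Therefore $\mathbf q$ is injective on $\mathcal B_T$, and the full preimage of $\mathbf q(\mathcal B_T)$ consists of $\mathcal B_T$ and its mirror image in the plane $x_1=0$.

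The Jacobian matrix of $\mathbf q$ has rows $(-1,(x-o_j)/r_j)$. On $\mathcal B_T$ its determinant has absolute value
$$\frac{|x_1|\,d}{r_0r_1r_2r_3}\asymp T^{-4}.$$
The derivatives of $\mathbf q$ are bounded there. Hence the derivatives of order $l\ge1$ of the inverse map are $O(T^{8l})$. It follows that for each $f\in C_0^\infty(\mathcal B_T)$ there is $\tilde f\in C_0^\infty((2,5)^4)$ with

$$f^\sharp=\frac{\tilde f(\mathbf q)}{r_0r_1r_2r_3},\qquad \|\tilde f\|_{C^l}\le C_lT^{4+8l}\|f\|_{C^l}.\tag{2.10}$$

*Separation of variables.* Take $\beta\in C_0^\infty((1,6))$ equal to $1$ on $[2,5]$. Since $(1,6)$ has length less than $2\pi$, Fourier series give
$$\tilde f(\mathbf q)=\sum_{\nu\in\mathbb Z^4}c_\nu\prod_{j=0}^3\beta(q_j)e^{i\nu_jq_j},\qquad |c_\nu|\le C_l(1+|\nu|)^{-l}\|\tilde f\|_{C^l}.$$
Fix $\beta_j\in C_0^\infty((10+4j,11+4j))$ of integral one. Define $h_{j,\nu}\in C_0^\infty((1,23))$ by
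$$-h_{j,\nu}'(q)=\beta(q)e^{i\nu_jq}-\beta_j(q)\int\beta(\lambda)e^{i\nu_j\lambda}d\lambda .$$
For $t\ge0$, the function $v_{j,\nu}=h_{j,\nu}(q_j)/r_j$ is a smooth free wave. Its data are supported in $|x|\le25$ and have $C^k$ norm $O((1+|\nu|)^k)$.

Expand $\prod_j\dot v_{j,\nu}$. Every term containing some $\beta_j$ vanishes, because $|q_i-q_j|\le2$ while the supports of $\beta,\beta_0,\dots,\beta_3$ are more than $2$ apart. Consequently
$$f^\sharp=\sum_\nu c_\nu\prod_{j=0}^3\dot v_{j,\nu},$$
with convergence in $C^\infty$. Apply (2.9) to each term, and use (2.10) with $l=4k+5$. We get
$$\|\partial_tEf^\sharp\|_{(2T)}\le CT^{5+8l}\|f\|_{C^l}.$$
This contradicts Proposition 5. ∎

### 2.5. Conclusion

By Baire's theorem, some $D\in\mathcal D$ lies in none of the sets $\mathcal F_{\varepsilon,n}$ with $\varepsilon>0$ rational and $n\in\mathbb N$. Give $v$ the data $\varepsilon D$. The data of (I) now have the form $\varepsilon(u_0,u_1)$, with $u_0,u_1$ independent of $\varepsilon$.

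For each rational $\varepsilon>0$, the ratio $\|\dot w\|_{(t)}/(1+t)$ is unbounded. So (2.1) fails at some finite time. By continuous dependence, it fails at the same time for all nearby $\varepsilon$. For all these $\varepsilon$ the solution is not global. ∎

The same argument shows that the blow-up persists under sufficiently small smooth perturbations, supported in $|x|\le25$, of all the data.

## 3. Proof of Theorem 2

In this section constants are independent of $\varepsilon$, and $\varepsilon$ is small.

### 3.1. The asymptotic system

The null forms do not contribute to (1.2). Thus $A$ and $V$ are constant, and
$$B'=(\tfrac12+i)AB,\qquad G'=2iAG+(\operatorname{Re}B)^2,\qquad P'=(\operatorname{Re}B)^2,$$
$$Z'=-(P+3\operatorname{Re}G)Z.$$
These equations can be integrated in order. We find $Z(s)=Z(0)e^{-\mathcal H(s)}$, where
$$\mathcal H(s)=P(0)s+3\operatorname{Re}\Big(G(0)\int_0^se^{2iA\sigma}d\sigma\Big)+\int_0^s(s-\sigma)\Big[1+3\,\frac{\sin2A(s-\sigma)}{2A(s-\sigma)}\Big](\operatorname{Re}B(\sigma))^2d\sigma.$$
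The bracket is positive, because $\sin x/x\ge-1/\pi$. For data of norm at most one we therefore have $\mathcal H(s)\ge-4s$.

The explicit formulas show that $B,G,P,\mathcal H$, and each of their derivatives with respect to the data, are $O(e^{2s})$. Each derivative of $Z$ is $e^{-\mathcal H}$ times a polynomial in $Z(0)$ and the derivatives of $\mathcal H$. This proves (WN).

### 3.2. The data and the background

Fix a real $h\in C_0^\infty((1/2,2))$ with $h'(1)=-1$. Fix a real $k\in C_0^\infty(\mathbb R)$, supported in $[0,1/2]$, such that
$$\eta(\xi):=k(\xi)^2=\exp(-\log^2\xi)\qquad\text{for small }\xi>0.$$
Take $a=\varepsilon h(q)/r$ and $v=\varepsilon k(1-q)/r$. Give $b$ the same Cauchy data as $a$, and give $g,p,z$ zero data.

The functions $b,g,p$ solve linear equations in succession. They are global and radial, and they vanish for $q\ge2$. Put
$$\alpha=\dot p+3\operatorname{Re}\dot g,\qquad \Sigma=\{t\ge0,\ 1/2\le q\le2\}.$$

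**Lemma 7.** *In $\Sigma$ we have $|\alpha|+|\partial\alpha|\le C\varepsilon^2$. On the ray $q=1$, with $\tau=\varepsilon\log r$,*
$$r\alpha=\varepsilon e^\tau\big(j(\tau)+O(e^{-\tau})+O(\varepsilon)\big),\tag{3.1}$$
*where*
$$j(\tau)=\int_0^\infty(1+3\cos2x)\cos^2(\tau-x)\,e^{-x}dx.$$

*Proof.* For radial $u$ put $u_\pm=\frac12(\partial_t\pm\partial_r)(ru)$, so that $r\dot u=u_++u_-$. If $\Box u=2\lambda\dot a\dot u+2r^{-2}f$ with $|\lambda|\le2$, then

$$(\partial_t+\partial_r)u_-=(\partial_t-\partial_r)u_+=\lambda\dot a(u_++u_-)+f/r.\tag{3.2}$$

Let $\theta\in\{1/8,1/4\}$. Suppose that $u=0$ for $q\ge2$, that $|u_\pm|\le M$ at $t=0$, and that $|f|\le Mr^\theta$ in $\Sigma$. We claim that

$$|u_-|\le CMr^\theta,\qquad |u_+|\le CMr^{\theta-1}\qquad\text{in }\Sigma.\tag{3.3}$$

Let $N$ be the supremum of $r^{-\theta}(|u_+|+|u_-|)$ in $\Sigma$ up to a finite time. The right side of (3.2) is $O((M+\varepsilon N)r^{\theta-1})$. Integration along outgoing characteristics gives $|u_-|\le C(M+\varepsilon N)r^\theta$. An incoming characteristic, followed backward, reaches $q=2$ or $t=0$ within unit time. Hence $|u_+|\le C(M+\varepsilon N)r^{\theta-1}$. For small $\varepsilon$ we get $N\le CM$, and (3.3) follows.

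Apply (3.3) to $b$, with $\lambda=\frac12+i$, $f=0$, $\theta=1/8$ and $M=C\varepsilon$. Then apply it to $g$ and $p$, with $\lambda=2i$ and $\lambda=0$ respectively, and with $f=(\operatorname{Re}r\dot b)^2$, $\theta=1/4$ and $M=C\varepsilon^2$.

Differentiating in $t$ replaces $f$ by $\dot f+\lambda r^2\ddot a\dot u$. So (3.3) applies in turn to $\dot b,\dot g,\dot p$, with the same choices of $\theta$ and $M$. We obtain
$$|r\alpha|+|\partial(r\alpha)|\le C\varepsilon^2r^{1/4},$$
which gives the first assertion.

On $q=1$ we have $r\dot a=\varepsilon$. With $s=\log r$, (3.2) becomes
$$\partial_su_-=\lambda\varepsilon(u_-+u_+)+f.$$
Since $b_-=\varepsilon$ at $s=0$ and $b_+=O(\varepsilon e^{-7s/8})$, we get $b_-=\varepsilon e^{(1/2+i)\varepsilon s}(1+O(\varepsilon))$. Therefore
$$(\operatorname{Re}r\dot b)^2=\varepsilon^2e^{\varepsilon s}\cos^2(\varepsilon s)+O(\varepsilon^3e^{\varepsilon s}+\varepsilon^2e^{-s/2}).$$
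Now integrate the equations for $p_-$ and $g_-$, using $p_+,g_+=O(\varepsilon^2e^{-3s/4})$. The result is
$$r\alpha=\varepsilon\int_0^\tau(1+3\cos2x)\,e^{\tau-x}\cos^2(\tau-x)\,dx+O(\varepsilon^2e^\tau),$$
which gives (3.1). ∎

The function $j$ is continuous and $\pi$-periodic. From
$$(1+3\cos2x)\sin^2x=-\tfrac14+\cos2x-\tfrac34\cos4x$$
we compute
$$j(\pi/2)=-\tfrac14+\tfrac15-\tfrac3{68}=-\tfrac8{85}<0.$$
Fix $c_1>0$ such that $j\le-c_1$ on $[\pi/2,\pi/2+c_1]$. Choose $\tau_*\in\pi/2+\pi\mathbb Z$ with $0\le\tau_*-3\log(1/\varepsilon)<\pi$, and set
$$T=e^{(\tau_*+c_1)/\varepsilon}\le\exp\big(4\varepsilon^{-1}\log(1/\varepsilon)\big).$$
Define $H(\rho)=\int_1^\rho\alpha|_{q=1}\,dr$ for $\rho\ge1$, and $H(\rho)=0$ for $\rho\le1$. Put
$$\Lambda(\rho)=\max_{\rho'\le\rho}e^{H(\rho')-H(\rho)}\ge1.$$
Taking $\rho'=e^{\tau_*/\varepsilon}$ and using (3.1), we obtain

$$\Lambda(T)\ge\exp(c\,\varepsilon^{-3}).\tag{3.4}$$

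### 3.3. Blow-up in a thin layer

Suppose the solution is smooth on $[0,T]$. Then $z$ is radial. It vanishes for $q\ge1$, because $v$ does. Put
$$U=r(1-e^{-z}),\qquad\text{so that }U<r.$$
Use the null coordinates $\xi=1-q$ and $\rho=(1+t+r)/2$. Then $r=\rho-\xi/2$, $\partial_t=\partial_\xi+\frac12\partial_\rho$ and $\partial_t^2-\partial_r^2=2\partial_\xi\partial_\rho$.

The last equation of (II) says that $(\Box+2\alpha\partial_t)e^{-z}=Q_0(v)e^{-z}$. Equivalently,

$$U_{\xi\rho}+\alpha U_\xi+\tfrac12\alpha U_\rho=S\,(1-U/r),\tag{3.5}$$

where
$$S=-\frac r2Q_0(v)=\frac{\varepsilon^2}2\Big(\frac{\eta'(\xi)}{r^2}+\frac{\eta(\xi)}{r^3}\Big).$$

We work in the layer
$$\mathcal L=\{0\le\xi\le\delta,\ t\ge0,\ \rho\le T\},\qquad \delta=T^{-5}.$$
The function $U$ and its first derivatives vanish on $\xi=0$ and on $t=0$. By Lemma 7, and since $\alpha=0$ at $t=0$, we have in $\mathcal L$
$$|\alpha|\le1,\qquad |H'|\le1,\qquad |\alpha-H'(\rho)|\le\delta.$$
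On $(0,\delta]$, the function $\eta'=2\xi^{-1}\log(1/\xi)\,\eta$ is increasing and is at least $\eta$. With $\sigma=\varepsilon^2\eta'(\delta)\le1$, it follows that

$$\frac{\varepsilon^2\eta'(\xi)}{2T^2}\le S\le2\sigma\qquad\text{in }\mathcal L.\tag{3.6}$$

Let $N=\sup_{\mathcal L}|U_\xi|/\Lambda(\rho)$. Integration in $\xi$ gives $|U|\le\delta N\Lambda$. Viewing (3.5) as an ordinary differential equation in $\xi$ for $U_\rho$ gives $|U_\rho|\le C\delta(N+\sigma)\Lambda$. Hence
$$\partial_\rho U_\xi+H'(\rho)U_\xi=S+O\big(\delta(N+\sigma)\Lambda(\rho)\big).$$
By definition, $e^{H(\rho')-H(\rho)}\Lambda(\rho')\le\Lambda(\rho)$ for $\rho'\le\rho$. Integrating from $t=0$ therefore yields

$$U_\xi(\xi,\rho)=\int_{1-\xi/2}^\rho e^{H(\rho')-H(\rho)}S(\xi,\rho')\,d\rho'+O\big(T\delta(N+\sigma)\Lambda(\rho)\big).\tag{3.7}$$

It follows that $N\le2T\sigma+CT\delta(N+\sigma)$, and so $N\le3T\sigma$.

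Since $|H'|\le1$, there is a unit subinterval of $[1,T]$ on which $e^{H(\rho')-H(T)}\ge\Lambda(T)/e$. By (3.6) and (3.7),
$$U_\xi(\xi,T)\ge\Lambda(T)\Big(\frac{\varepsilon^2\eta'(\xi)}{2eT^2}-CT^2\delta\sigma\Big).$$
Integrate over $0\le\xi\le\delta$, and use $\delta\sigma=2\varepsilon^2\eta(\delta)\log(1/\delta)$ and (3.4):
$$\begin{aligned}U(\delta,T)&\ge\varepsilon^2\eta(\delta)\Lambda(T)\Big(\frac1{2eT^2}-CT^2\delta\log\frac1\delta\Big)\\&\ge\varepsilon^2T^{-3}\exp\big(c\,\varepsilon^{-3}-25\log^2T\big).\end{aligned}$$
Since $\log^2T=O(\varepsilon^{-2}\log^2(1/\varepsilon))$, the right side exceeds $T$ for small $\varepsilon$. This contradicts $U<r\le T$. Hence $T_\varepsilon\le T$. ∎

**Remark.** The data vanish for $|x|<1/2$, and the proof uses only the domain of dependence of $\{|x|\ge1/2\}$. The same upper bound therefore holds for the Dirichlet problem of [11] outside any smooth obstacle contained in $\{|x|<1/2\}$.

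## 4. Proof of Theorem 3

We follow the usual scheme of energy estimates and integration along outgoing rays (compare [1, 10]). The additional ingredient is a shadowing argument, which replaces any structural or stability hypothesis on (1.2).

Let $\Gamma$ range over the translations, rotations, Lorentz boosts and the scaling field. Put
$$|u|_k=\sum_{|I|\le k}|\Gamma^Iu|,\qquad |\partial u|_k=\sum_{|I|\le k}|\partial\Gamma^Iu|,\qquad E_k(t)=\big\||\partial u|_k(t)\big\|_{L^2}.$$
Let the data be supported in $|x|\le R$. Assume that, on an interval $[0,T']\subset[0,T]$,

$$E_8(t)\le m(1+t)^{1/10},\qquad m=B\varepsilon.\tag{4.1}$$

We will choose a large $B$ and a small $\delta$, and then take $\varepsilon$ so small that $m\ll\delta$. The constants $C$ and $C_i$ below do not depend on $B,\delta,\varepsilon$ or $T$.

*Step 1: reduction to the asymptotic system.* The Klainerman–Sobolev inequality (see [4]) states that
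$$(1+t+r)\langle q\rangle^{1/2}|f(t,x)|\le C\big\||f|_2(t)\big\|_{L^2}.$$
Apply it, and then integrate in $r$ from $r=t+R$. This gives

$$|\partial u|_6\le Cm(1+t)^{-9/10}\langle q\rangle^{-1/2},\qquad |u|_6\le Cm(1+t)^{-9/10}\langle q\rangle^{1/2}.\tag{4.2}$$

Where $r\le(1+t)/2$, this already gives $|\partial u|_6\le Cm/(1+t)$.

Consider the region $(1+t)/2\le r\le t+R$. An outgoing radial ray enters it at a radius $r_0\asymp\langle q\rangle$, with $r_0\ge1/2$, and then stays in it. Parametrize the ray by $s=\log(r/r_0)$, so that $0\le s\le C_1\log(2+T)$. For $|I|\le4$ put
$$Y_I=\tfrac12(\partial_t-\partial_r)(r\Gamma^Iu).$$
In this region $r(\partial_t+\partial_r)f$ and $r(\nabla_x-\omega\partial_r)f$ are $O(|f|_1)$. Together with the polar form of $\Box$, this gives

$$r\,\partial\Gamma^Iu=(1,-\omega)Y_I+O(|u|_5),\qquad 2\frac{dY_I}{ds}=r^2\Box\Gamma^Iu+\Delta_{S^2}\Gamma^Iu.\tag{4.3}$$

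By (4.2), along the ray we have $|u|_6\le Cmr^{-2/5}$ and $r|\partial u|_4\le Cmr^{1/10}$. Also $|Y_I|\le Cm$ at $s=0$. Taking $|I|=0$, we obtain

$$\frac{dY}{ds}=Q_\omega(Y)+O(me^{-s/4}),\qquad |Y(0)|\le Cm.\tag{4.4}$$

*Step 2: shadowing.* Take $\delta$ so small that each $Q_\omega$ has Lipschitz constant at most $1/8$ on $|Y|\le2\delta$. Suppose that $|Y|\le\delta$ on $[0,s_1]$. Solve (1.2) backward from $\tilde Y(s_1)=Y(s_1)$. As long as $|\tilde Y|\le2\delta$, Gronwall's inequality and (4.4) give
$$|\tilde Y(s)-Y(s)|\le Cm\int_s^{s_1}e^{(\sigma-s)/8}e^{-\sigma/4}d\sigma\le Cm<\delta.$$
So $\tilde Y$ extends to $s=0$, and $|\tilde Y(0)|\le C_2m$. By the scaling of the flow,
$$|Y(s_1)|=|\Phi^\omega_{s_1}(\tilde Y(0))|\le C_2m\,\mathcal G\big(C_1C_2m\log(2+T)\big).$$
Choose the constants $C$ and $c$ in (1.3) to be $C_1C_2B$ and $\delta/(2C_2B)$. The hypothesis of (1.3) then gives $|Y(s_1)|\le\delta/2$. By continuity, $|Y|\le\delta$ on the whole ray up to time $T'$. Consequently

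$$|\partial u|\le C\delta(1+t)^{-1}\qquad\text{on }[0,T']\times\mathbb R^3.\tag{4.5}$$

*Step 3: closing the estimates.* Since $|\partial u|_6\le1$, Leibniz's rule gives, for $|I|\le k\le8$,

$$|\Box\Gamma^Iu|\le C|\partial u|\,|\partial u|_k+C|\partial u|_{\min(k-1,4)}\,|\partial u|_{k-1}.\tag{4.6}$$

The last term is absent when $k=0$. Let $y_k=\sum_{|I|\le k}|Y_I|$. For $1\le k\le4$, (4.3), (4.5) and (4.6) imply, almost everywhere,
$$\frac{dy_k}{ds}\le C\delta(y_k+m)+C(y_{k-1}+m)^2+Cme^{-s/4}.$$
Starting from $y_0\le\delta$, induction gives $y_k\le C\delta e^{C\delta s}$. Hence $|\partial u|_4\le C\delta(1+t)^{-1+C\delta}$ everywhere. The energy inequality and (4.6) now give, with $E_{-1}=0$,
$$E_k(t)\le C\varepsilon+C\delta\int_0^t\Big[(1+\tau)^{-1}E_k(\tau)+(1+\tau)^{-1+C\delta}E_{k-1}(\tau)\Big]d\tau.$$
By Gronwall's inequality and induction on $k\le8$,
$$E_8(t)\le C_3\varepsilon(1+t)^{C_3\delta}.$$
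Choose $B=2C_3$ and $\delta\le1/(10C_3)$. This improves (4.1) by a factor of two. The continuity argument and the standard continuation criterion give $T_\varepsilon>T$, which proves (1.3).

Under (WN) we have $\mathcal G(s)\le C_0e^{C_0s}$. The hypothesis of (1.3) then holds for small $\varepsilon$ whenever $\log(2+T)\le c''\varepsilon^{-1}\log(1/\varepsilon)$, with $c''$ small. If $\mathcal G$ is bounded, it holds for every $T$ once $\varepsilon$ is small. This proves the two remaining assertions. ∎
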